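\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\ra}{\rightarrow}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ZZ}{\mathcal{Z}}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{On tensor powers and central sequences of $C^*$-algebras without characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The Jiang--Su algebra $\ZZ$ is shown to embed unitally into the infinite maximal tensor power of every unital $C^*$-algebra without characters. It is deduced that a separable $C^*$-algebra is $\ZZ$-stable if and only if its central sequence algebra has no characters. This answers questions of Dadarlat--Toms and Kirchberg--R{\o}rdam. Neither simplicity nor nuclearity is assumed. The proof rests on a squeezing argument in tensor powers.
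\end{abstract}

\section{Introduction}
A theorem of McDuff (\cite{mcduff}) states that a separably acting $\mathrm{II}_1$ factor absorbs the hyperfinite factor as soon as its central sequence algebra is not commutative. For $C^*$-algebras the role of the hyperfinite factor is played by the Jiang--Su algebra $\ZZ$ (\cite{jiang-su}), whose absorption is the regularity hypothesis of the classification programme. A separable $C^*$-algebra $A$ is $\ZZ$-stable precisely when $\ZZ$ embeds unitally into the central sequence algebra $F(A)$ (\cite{kirchberg,toms-winter}). Noncommutativity of $F(A)$ is much too weak to produce such an embedding, since it holds whenever $A$ is not of type I (\cite{ando-kirchberg}). Kirchberg and R{\o}rdam asked in \cite{kr-char} whether it is enough that $F(A)$ has no characters. They related this to a question going back to Dadarlat and Toms (\cite{dadarlat-toms}): does $\ZZ$ embed unitally into the infinite tensor power of every unital $C^*$-algebra without characters?

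The earlier results known to us either assume more or conclude less. In \cite{dadarlat-toms} the infinite minimal tensor power is proved to be $\ZZ$-stable if it contains a unital subhomogeneous subalgebra without characters. In \cite{kr-char} the absence of characters of $F(A)$ is shown to imply the strong corona factorization property, and further regularity is derived from stronger divisibility assumptions on $F(A)$. The latter build on the divisibility numbers of \cite{robert-rordam}. Perera, Thiel and Vilalta (\cite{ptv}) obtain $\ZZ$-stability when $F(A)$ is pure. For simple nuclear $C^*$-algebras, $\ZZ$-stability has recently been derived from comparison and divisibility properties of the algebra itself (\cite{openai,regular}).

The present paper answers both questions in the affirmative. We prove that if $D$ is unital and has no characters, then some finite maximal tensor power of $D$ receives a unital $*$-homomorphism from the dimension drop algebra $Z_{2,3}$. Hence $\ZZ$ embeds unitally into the infinite tensor power (Theorem \ref{thm-powers}), and a separable $C^*$-algebra $A$ is $\ZZ$-stable if and only if $F(A)$ has no characters (Theorem \ref{thm-central}).

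Two of our constructions have loose analogues in Bassi's work on stability of transformation group $C^*$-algebras (\cite{bassi}), where finitely many pieces of an element are moved to positions in which all unwanted products vanish. For a \textit{squeezing} action this turns a finite sum into a nilpotent element (\cite{bassi} Proposition 2.5). For a \textit{paradoxical} action it assembles the square roots of a partition of unity into an isometry (\cite{bassi} Proposition 3.6, adapted there from \cite{sierakowski}). We carry out our constructions with no group acting, using additional tensor factors to provide the room. The first part of the work creates this room, in the form of orthogonal full elements, and uses it to obtain a full nilpotent element. In the second part such elements are combined into one whose defect is a tensor power, and the defect is squeezed under a prescribed full element. The last two parts apply the outcome to infinite tensor products and to central sequence algebras.

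\subsection{Notation}
Unital $C^*$-algebras are nonzero, and a character is a unital $*$-homomorphism to $\cc$. Unless otherwise indicated, $\otimes$ is the maximal tensor product. We write $D^{\otimes n}$ and $D^{\otimes \infty}$ for the maximal tensor powers of a unital $C^*$-algebra $D$, and $a^{(j)}$ for the copy of $a \in D$ in the $j$-th factor. For a self-adjoint element $h$ we put $\osc(h) = \max \spec(h) - \min \spec(h)$.

An element of a unital $C^*$-algebra $E$ is \textit{full} if it lies in no proper ideal or, equivalently, if it is nonzero in every simple quotient. If $k \in E$ is positive and full, there are $a_1,\dots,a_M \in kE$ with $\sum_i a_i^*a_i = 1$. For positive $a,b \in E$ we write $a \precsim b$ if $a = \lim_n r_n^* b r_n$ for some $r_n \in E$. This relation is transitive and holds whenever $a \leq b$ or $ba = a$. Moreover $v^*v \precsim b$ for every $v \in bE$. Finally,
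\[
Z_{2,3} = \{ f \in C([0,1], M_2 \otimes M_3) \; : \; f(0) \in M_2 \otimes 1, \ f(1) \in 1 \otimes M_3 \}.
\]

\section{Full nilpotent elements}
A unital $C^*$-algebra without characters is generated as an ideal by finitely many elements of square zero, but their sum has no reason to be nilpotent. The aim of this section is to separate them inside a tensor power. We begin with a standard description of simple quotients.

\begin{lem}
\label{lem-quot}
Let $B_1,\dots,B_n$ be unital $C^*$-algebras and let $Q$ be a simple quotient of $B_1 \otimes \dots \otimes B_n$. Then the image $Q_j$ of each $B_j$ is simple, and multiplication identifies $Q$ with $Q_1 \otimes_{\min} \dots \otimes_{\min} Q_n$.
\end{lem}
\begin{proof}
By induction it suffices to treat $n=2$. Let $I$ be a nonzero closed ideal of $Q_1$, with approximate unit $(e_\lambda)$. The closed span of $IQ_2$ is a nonzero ideal of $Q$, so it contains $1$. Since $e_\lambda z \ra z$ for every $z$ in this span, we get $1 \in I$. Thus $Q_1$ is simple, and so is $Q_2$. Being unital, both are algebraically simple with centre $\cc$. Their algebraic tensor product is therefore simple and injects into $Q$. By minimality of the spatial norm, $Q$ surjects onto $Q_1 \otimes_{\min} Q_2$, and this map is injective because $Q$ is simple.
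\end{proof}

The key step is to replace a finite family, some member of which is non-scalar in any given quotient, by a single element that is non-scalar in all of them.

\begin{pro}
\label{prop-osc}
Let $D$ be a unital $C^*$-algebra without characters. There are $m \in \nn$, $\gamma > 0$ and a self-adjoint $H \in D^{\otimes (m+1)}$ such that $\osc(\pi(H)) \geq \gamma$ for every simple quotient $\pi : D^{\otimes (m+1)} \ra Q$.
\end{pro}
\begin{proof}
The algebraic ideal generated by the commutators contains $1$, since otherwise $D$ would have a nonzero commutative quotient. Hence
\begin{equation}
\label{eq-witness}
1 = \sum_{i=1}^m b_i [h_i, c_i] d_i
\end{equation}
for some $b_i,c_i,d_i \in D$ and self-adjoint $h_i \in D$. Put $\delta = (\sum_i \|b_i\| \|c_i\| \|d_i\|)^{-1}$. For self-adjoint $h$, subtracting the midpoint of the spectrum gives $\|[h,c]\| \leq \osc(h) \|c\|$. So in every nonzero quotient of $D$ the image of some $h_i$ has oscillation at least $\delta$. Define
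\[
H = \sum_{1 \leq j < l \leq m+1} \ \sum_{i=1}^m h_i^{(j)} h_i^{(l)}.
\]

By Lemma \ref{lem-quot}, $Q$ is the minimal tensor product of quotients $\pi_j : D \ra Q_j$, $1 \leq j \leq m+1$. For each $j$ choose states $\varphi_j, \psi_j$ on $Q_j$ such that the vector
\[
\xi_j = \big( (\varphi_j - \psi_j)(\pi_j(h_i)) \big)_{i=1}^m \in \rr^m
\]
has Euclidean norm at least $\delta$. The $m+1$ unit vectors $\eta_j = \xi_j / \|\xi_j\|$ satisfy a nontrivial linear relation. Dividing by a coefficient of largest modulus, we can write $\eta_j = \sum_{l \neq j} t_l \eta_l$ for some $j$, with all $|t_l| \leq 1$. Taking the inner product with $\eta_j$, we find $l \neq j$ such that $|\langle \eta_j, \eta_l \rangle| \geq 1/m$. Thus
\[
|\langle \xi_j, \xi_l \rangle| \geq \delta^2/m.
\]

Let $\Phi$ be the product functional on $Q$ whose $j$-th factor is $\varphi_j - \psi_j$, whose $l$-th factor is $\varphi_l - \psi_l$, and whose $p$-th factor is $\varphi_p$ for $p \neq j,l$. A summand of $H$ indexed by a pair other than $\{j,l\}$ has the unit in position $j$ or in position $l$, so its image is annihilated by $\Phi$. It follows that $\Phi(\pi(H)) = \langle \xi_j, \xi_l \rangle$. On the other hand $\Phi$ is a sum of two differences of states, whence $|\Phi(\pi(H))| \leq 2 \osc(\pi(H))$. The claim holds with $\gamma = \delta^2/(2m)$.
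\end{proof}

The existence of two orthogonal full positive elements is the $2$-splitting property considered in \cite{kr-char}. We can now establish it for tensor powers, with any number of elements.

\begin{pro}
\label{prop-split}
Let $D$ be a unital $C^*$-algebra without characters and let $L \in \nn$. Some finite tensor power of $D$ contains $L$ pairwise orthogonal full positive elements.
\end{pro}
\begin{proof}
Let $B = D^{\otimes (m+1)}$, $H$ and $\gamma$ be as in Proposition \ref{prop-osc}. After rescaling $H$ and $\gamma$ we may assume $\|H\| < 1/(2L)$. Choose $n$ with $n \gamma \geq 2$ and put $T = \sum_{j=1}^n H^{(j)} \in B^{\otimes n}$. For $1 \leq r \leq L$ let $f_r : \rr \ra [0,1]$ be a continuous function which is nonzero exactly on
\[
\Big( \frac{r-1}{L}, \frac{r}{L} \Big) + \zz.
\]
The elements $p_r = f_r(T)$ are positive and pairwise orthogonal.

Consider a simple quotient $Q = Q_1 \otimes_{\min} \dots \otimes_{\min} Q_n$ of $B^{\otimes n}$. Let $\lambda_j$ and $\mu_j$ be the least and greatest spectral values of the image of $H$ in $Q_j$, so that $\gamma \leq \mu_j - \lambda_j < 1/L$. The numbers
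\[
\sigma_s = \sum_{j \leq s} \mu_j + \sum_{j > s} \lambda_j, \qquad 0 \leq s \leq n,
\]
belong to the spectrum of the image of $T$ in $Q$. They increase in steps smaller than $1/L$, and $\sigma_n - \sigma_0 \geq 2$. The interval $[\sigma_0,\sigma_n]$ contains an open interval of length $1/L$ on which $f_r > 0$, and some $\sigma_s$ must fall in it. Hence $p_r$ is nonzero in $Q$. As $Q$ was arbitrary, $p_r$ is full.
\end{proof}

The elements $p_r$ do the work that disjoint translates do for a squeezing action.

\begin{thm}
\label{thm-nil}
Let $D$ be a unital $C^*$-algebra without characters. Some finite tensor power of $D$ contains a full element $z$ with $z^2 = 0$.
\end{thm}
\begin{proof}
Let $\pi$ be a simple quotient of $D$. Since $\pi(D) \neq \cc$, there are a self-adjoint $h \in D$ and continuous functions $f,g$ with $fg = 0$ such that $\pi(f(h))$ and $\pi(g(h))$ are nonzero. By simplicity $\pi(f(h) d g(h)) \neq 0$ for some $d \in D$, and $f(h) d g(h)$ has square zero. So the elements of square zero lie in no common proper ideal. As $D$ is unital, finitely many of them, say $z_1,\dots,z_L$, generate $D$ as an ideal.

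Take pairwise orthogonal full positive elements $p_1,\dots,p_L \in D^{\otimes n}$, as in Proposition \ref{prop-split}, and set
\[
z = \sum_{r=1}^L p_r \otimes z_r \in D^{\otimes n} \otimes D.
\]
Then $z^2 = \sum_r p_r^2 \otimes z_r^2 = 0$. The ideal generated by $z$ contains $(p_r \otimes 1) z = p_r^2 \otimes z_r$. Since $p_r^2$ is full, it contains $1 \otimes z_r$ for every $r$, and therefore it contains $1$.
\end{proof}

\section{Squeezing and dimension drop algebras}
In this section we pass from a full element of square zero to a unital image of $Z_{2,3}$. We use the following criterion, which is the case $n=2$ of the implication (ii)$\Rightarrow$(iv) in \cite{rordam-winter} Proposition 5.1.

\begin{thm}[R{\o}rdam--Winter]
\label{thm-rw}
Let $B$ be a unital $C^*$-algebra. Suppose that there are $\varepsilon > 0$ and a contraction $y \in B$ such that $y^2 = 0$ and
\[
1 - y^*y - yy^* \precsim (y^*y - \varepsilon)_+ .
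\]
Then there is a unital $*$-homomorphism $Z_{2,3} \ra B$.
\end{thm}

We call $1 - y^*y - yy^*$ the \textit{defect} of $y$. The required comparison will come from the following property.

\begin{defn}
\label{defn-sq}
A positive element $q$ of a unital $C^*$-algebra $E$ is \textit{squeezable} if for every full positive $b \in E$ there is $n \in \nn$ such that
\[
1 \otimes q^{\otimes n} \precsim b \otimes 1 \qquad \mbox{in } E \otimes E^{\otimes n}.
\]
\end{defn}

\begin{pro}
\label{prop-sq}
Let $E$ be a unital $C^*$-algebra and $q \in E$ a positive element. If $qk = 0$ for some full positive $k \in E$, then $q$ is squeezable.
\end{pro}
\begin{proof}
Let $b$ be full and positive. Choose $a_1,\dots,a_M \in kE$ and $b_1,\dots,b_M \in bE$ with
\[
\sum_{i=1}^M a_i^* a_i = \sum_{c=1}^M b_c^* b_c = 1,
\]
adding zeros if necessary so that the two lists have the same length. Note that $q^{1/2} a_i = 0$ for all $i$. Put $e_i = a_i^* a_i$, $n = M^3$ and $r = q^{\otimes n}$.

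Let $\mathcal{S}$ be the family of subsets $S \subset \{1,\dots,n\}$ with $1 \leq |S| \leq M^2$. For $S \in \mathcal{S}$ there are unique $c(S), i(S) \in \{1,\dots,M\}$ such that
\[
|S| = (c(S)-1) M + i(S).
\]
Define elements of $E^{\otimes n}$ by
\[
w_S = \Big( \prod_{j \in S} a_{i(S)}^{(j)} \Big) r^{1/2}, \qquad e_S = \prod_{j \in S} e_{i(S)}^{(j)}.
\]
Then $w_S^* w_S = r^{1/2} e_S r^{1/2}$. If $S \neq S'$, pick $j$ in their symmetric difference. The $j$-th factor of the elementary tensor $w_S^* w_{S'}$ has the form $q^{1/2} a_i^* q^{1/2}$ or $q^{1/2} a_i q^{1/2}$, and so $w_S^* w_{S'} = 0$.

We claim that
\begin{equation}
\label{eq-cover}
\sum_{S \in \mathcal{S}, \ c(S) = c} e_S \geq 1 \qquad \mbox{for } c = 1,\dots,M.
\end{equation}
For a word $\theta \in \{1,\dots,M\}^n$ put $e_\theta = e_{\theta_1} \otimes \dots \otimes e_{\theta_n}$. These elements are positive and sum to $1$. Moreover, $e_S$ is the sum of the $e_\theta$ over the words which take the constant value $i(S)$ on $S$. Fix $c$ and $\theta$. Since $n = M^3$, some letter $i$ occurs at least $M^2$ times in $\theta$. Let $S$ consist of $(c-1)M + i$ of these occurrences. Then $c(S) = c$ and $i(S) = i$, so $e_\theta$ appears in the expansion of $e_S$. Thus every $e_\theta$ appears at least once on the left of (\ref{eq-cover}), which proves the claim.

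Now let
\[
v = \sum_{S \in \mathcal{S}} b_{c(S)} \otimes w_S \in (b \otimes 1)(E \otimes E^{\otimes n}).
\]
The mixed terms of $v^*v$ vanish, and (\ref{eq-cover}) gives
\[
v^* v = \sum_{c=1}^M b_c^* b_c \otimes r^{1/2} \Big( \sum_{c(S) = c} e_S \Big) r^{1/2} \geq \sum_{c=1}^M b_c^* b_c \otimes r = 1 \otimes r.
\]
Hence $1 \otimes r \precsim v^* v \precsim b \otimes 1$.
\end{proof}

\begin{rem}
The element $v$ resembles the isometries attached to a paradoxical action in \cite{bassi} Proposition 3.6. The $e_S$ play the part of the open cover, and the subsets $S$ label the disjoint positions to which its members are moved. Counting arguments in tensor powers are also used in \cite{robert-rordam} and \cite{kr-char}.
\end{rem}

It remains to find nilpotent elements whose defects are tensor powers. That commuting order zero maps can be merged is known (see \cite{kr-central} Section 7). In our situation there is an explicit formula, a version of the Jordan--Wigner transformation (\cite{jordan-wigner}), which requires the following preparation.

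\begin{lem}
\label{lem-prep}
Let $E$ be a unital $C^*$-algebra containing a full element of square zero. There are a contraction $x \in E$, an element $V \in E$ and a full positive $k \in E$ such that, with $q = 1 - x^*x - xx^*$,
\begin{itemize}
\item[(i)] $x^2 = 0$ and $V^*V = VV^* = q$;
\item[(ii)] $Vx + xV = 0$ and $V^*x + xV^* = 0$;
\item[(iii)] $x^*x k = k$ and $qk = Vk = V^*k = 0$.
\end{itemize}
\end{lem}
\begin{proof}
Let $z$ be full with $z^2 = 0$ and put $h = z^*z$. The full elements of a unital $C^*$-algebra form an open set, so $k = (h - 2\varepsilon)_+$ is full for some $\varepsilon > 0$. Choose continuous functions $f,g : [0,\infty) \ra [0,\infty)$ with the following properties: $f(0) = 0$ and $f = 1$ on $[\varepsilon,\infty)$; $g = 0$ on $[0,\varepsilon]$; and $t g(t)^2 \leq 1$ for all $t$, with equality for $t \geq 2\varepsilon$. Set
\[
x = z g(h), \qquad U = \exp(i \pi f(h)).
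\]
Then $x^*x = h g(h)^2$ is a contraction and $x^*xk = k$. From $hz = 0$ we get $x^2 = 0$ and $Ux = U^*x = x$. Since $f = 1$ on the support of $g$, we also have $xU = xU^* = -x$. So $U$ anticommutes with $x$ and $x^*$, and consequently commutes with $q$.

The element $q$ is a positive contraction, because $x^*x$ and $xx^*$ are orthogonal. It commutes with $x$, as $qx = x - xx^*x = xq$. Hence $V = U q^{1/2}$ satisfies (i) and (ii). Finally $x^*k = x^*x^*xk = 0$, so $qk = 0$ and (iii) follows.
\end{proof}

\begin{pro}
\label{prop-jw}
With the notation of Lemma \ref{lem-prep}, define $y_n \in E^{\otimes n}$ by
\[
y_1 = x, \qquad y_{n+1} = x \otimes 1 + V \otimes y_n \in E \otimes E^{\otimes n}.
\]
For every $n$, the element $y_n$ is a contraction of square zero with defect $q^{\otimes n}$. Furthermore $y_{n+1}^* y_{n+1} (k \otimes 1) = k \otimes 1$.
\end{pro}
\begin{proof}
The first assertion holds for $n=1$. Assume it for $n$ and write $y = y_{n+1}$. Then
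\[
y^2 = x^2 \otimes 1 + (xV + Vx) \otimes y_n + V^2 \otimes y_n^2 = 0,
\]
while
\[
\begin{split}
y^*y &= x^*x \otimes 1 + x^*V \otimes y_n + V^*x \otimes y_n^* + q \otimes y_n^* y_n, \\
yy^* &= xx^* \otimes 1 + Vx^* \otimes y_n + xV^* \otimes y_n^* + q \otimes y_n y_n^*.
\end{split}
\]
The middle terms cancel in the sum, by (ii) and its adjoint. Therefore
\[
y^*y + yy^* = (1-q) \otimes 1 + q \otimes (1 - q^{\otimes n}) = 1 - q^{\otimes (n+1)},
\]
and in particular $y$ is a contraction. For the last assertion, multiply the formula for $y^*y$ on the right by $k \otimes 1$ and use (iii), together with $V^*xk = -xV^*k = 0$.
\end{proof}

The two propositions of this section now fit together.

\begin{thm}
\label{thm-drop}
Let $E$ be a unital $C^*$-algebra containing a full element of square zero. Then there is a unital $*$-homomorphism from $Z_{2,3}$ to a finite tensor power of $E$.
\end{thm}
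\begin{proof}
Let $q$ and $k$ be as in Lemma \ref{lem-prep}. By Proposition \ref{prop-sq}, applied with $b = k$, there is $n$ such that $1 \otimes q^{\otimes n} \precsim k \otimes 1$. Let $y = y_{n+1}$ be the element of Proposition \ref{prop-jw}. Since $y^*y$ acts as a unit on $k \otimes 1$, so does $2(y^*y - 1/2)_+$. Thus
\[
1 - y^*y - yy^* = q \otimes q^{\otimes n} \leq 1 \otimes q^{\otimes n} \precsim k \otimes 1 \precsim (y^*y - 1/2)_+,
\]
and Theorem \ref{thm-rw} applies.
\end{proof}

\section{The case of infinite tensor powers}
Fix a free ultrafilter $\omega$ on $\nn$. For a nonzero separable $C^*$-algebra $A$ with norm ultrapower $A_\omega$, Kirchberg's central sequence algebra is
\[
F(A) = (A_\omega \cap A') / \{ x \in A_\omega \; : \; xA = Ax = 0 \}.
\]
It is always unital, and it equals $A_\omega \cap A'$ when $A$ is unital. The algebra $A$ is $\ZZ$-stable if $A \otimes \ZZ \simeq A$. We rely on the following results.
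\begin{itemize}
\item[(a)] A separable $C^*$-algebra $A$ is $\ZZ$-stable if and only if there is a unital $*$-homomorphism $\ZZ \ra F(A)$ (\cite{kirchberg} Proposition 4.4; see also \cite{toms-winter} Section 2).
\item[(b)] If $B$ is separable and unital, and its infinite minimal tensor power contains a unital subhomogeneous subalgebra without characters, then this tensor power is $\ZZ$-stable (\cite{dadarlat-toms} Theorem 1.1).
\end{itemize}
Recall also that $\ZZ$ is unital, simple and infinite dimensional, so it has no characters.

\begin{thm}
\label{thm-powers}
For a unital $C^*$-algebra $D$ the following are equivalent:
\begin{itemize}
\item[(i)] $D$ has no characters;
\item[(ii)] there is a unital $*$-homomorphism $Z_{2,3} \ra D^{\otimes N}$ for some $N \in \nn$;
\item[(iii)] $\ZZ$ embeds unitally into $D^{\otimes \infty}$.
\end{itemize}
If $D$ is separable, they are also equivalent to each of
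\begin{itemize}
\item[(iv)] every $C^*$-completion of the infinite algebraic tensor power of $D$ is $\ZZ$-stable;
\item[(v)] the infinite minimal tensor power of $D$ is $\ZZ$-stable.
\end{itemize}
\end{thm}
\begin{proof}
$(i) \Rightarrow (ii)$: By Theorem \ref{thm-nil} some finite tensor power $E$ of $D$ contains a full element of square zero. Apply Theorem \ref{thm-drop} to $E$.

$(ii) \Rightarrow (iii)$: The algebra $Z_{2,3}$ is subhomogeneous and has no characters. It is nuclear, so its minimal and maximal tensor powers agree, and by (b) the algebra $Z_{2,3}^{\otimes \infty}$ contains $\ZZ$ unitally. Compose this inclusion with the unital $*$-homomorphism $Z_{2,3}^{\otimes \infty} \ra (D^{\otimes N})^{\otimes \infty} \simeq D^{\otimes \infty}$ induced by (ii). The composite is injective because $\ZZ$ is simple.

$(iii) \Rightarrow (iv)$: Let $P$ be a completion. Shifting the tensor factors gives, for each $n$, a unital $*$-homomorphism $D^{\otimes \infty} \ra P$ whose range commutes with the first $n$ factors. The restrictions of these maps to $\ZZ$ define a unital $*$-homomorphism $\ZZ \ra F(P)$, and (a) applies.

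The implication $(iv) \Rightarrow (v)$ is trivial. Finally, a character of $D$ induces characters of the maximal and the minimal tensor powers, so neither can contain $\ZZ$ unitally. Hence each of (iii) and (v) implies (i).
\end{proof}

The factors need not be equal, provided that characters are absent in a uniform way.

\begin{cor}
\label{cor-seq}
Let $(D_n)$ be a sequence of separable unital $C^*$-algebras such that the product $\prod_n D_n$ has no characters. Then every $C^*$-completion of the algebraic tensor product of the $D_n$ is $\ZZ$-stable.
\end{cor}
\begin{proof}
The elements occurring in an identity (\ref{eq-witness}) for $\prod_n D_n$ generate a separable unital subalgebra $D$ without characters, which maps unitally to every $D_n$. So $D^{\otimes \infty}$ maps unitally to every tail of the tensor product, and we conclude as in the proof of $(iii) \Rightarrow (iv)$.
\end{proof}

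The hypothesis of Corollary \ref{cor-seq} is not automatic: in \cite{robert-rordam} there are simple unital infinite dimensional $C^*$-algebras whose product has a character. We record two further consequences of Theorem \ref{thm-powers}, on stable rank and on transformation group $C^*$-algebras.

\begin{cor}
Let $D \neq \cc$ be a simple separable unital $C^*$-algebra with a tracial state. Its infinite minimal tensor power has stable rank one and an almost unperforated Cuntz semigroup.
\end{cor}
\begin{proof}
This tensor power is simple and has a tracial state, so it is finite. It is $\ZZ$-stable by Theorem \ref{thm-powers}. The Cuntz semigroup of a $\ZZ$-stable $C^*$-algebra is almost unperforated, and a simple unital finite $\ZZ$-stable $C^*$-algebra has stable rank one (\cite{rordam} Theorems 4.5 and 6.7).
\end{proof}

\begin{cor}
Let $G$ be a countable discrete group acting on a nonempty compact metrizable space $X$, and let $\bigoplus_\nn G$ act coordinatewise on $X^\nn$. Then $C(X^\nn) \rtimes_r \bigoplus_\nn G$ fails to be $\ZZ$-stable if and only if $G$ is amenable and fixes a point of $X$.
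\end{cor}
\begin{proof}
The crossed product is the infinite minimal tensor power of $D = C(X) \rtimes_r G$. A character of $D$ restricts to evaluation at a fixed point on $C(X)$. It also restricts to a character of $C^*_r(G)$, which forces $G$ to be amenable (\cite{brown-ozawa} Theorem 2.6.8). Conversely, if $G$ is amenable, a fixed point and the trivial representation define a character of $D$. Now use Theorem \ref{thm-powers}.
\end{proof}

\section{Central sequence algebras}
Central sequences can be reindexed so as to commute with one another. In particular, if $A$ is separable and $D$ is a separable unital subalgebra of $F(A)$, there is a unital $*$-homomorphism $D^{\otimes \infty} \ra F(A)$ (\cite{kirchberg} Corollary 1.13). As observed in \cite{kr-char}, this reduces the question about $F(A)$ to the one about maximal tensor powers.

\begin{thm}
\label{thm-central}
A nonzero separable $C^*$-algebra $A$ is $\ZZ$-stable if and only if $F(A)$ has no characters.
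\end{thm}
\begin{proof}
If $A$ is $\ZZ$-stable, then $F(A)$ contains $\ZZ$ unitally by (a), so it has no characters. Conversely, suppose that $F(A)$ has no characters. The elements occurring in an identity (\ref{eq-witness}) for $F(A)$ generate a separable unital subalgebra $D$ without characters. Theorem \ref{thm-powers} and the result just recalled give unital $*$-homomorphisms $\ZZ \ra D^{\otimes \infty} \ra F(A)$. By (a), $A$ is $\ZZ$-stable.
\end{proof}

The same reasoning works in the presence of a group action. Let $\alpha$ be an action of a countable discrete group on a separable unital $C^*$-algebra $A$, and let $F(A)^\alpha$ be the fixed point algebra of the induced action. Then $\alpha$ is cocycle conjugate to $\alpha \otimes \id_\ZZ$ if and only if $\ZZ$ embeds unitally into $F(A)^\alpha$. This is a case of \cite{szabo} Corollary 3.8, which is stated for the sequence algebra; one obtains the ultrapower version by passing to subsequences.

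\begin{cor}
An action $\alpha$ of a countable discrete group on a separable unital $C^*$-algebra $A$ is cocycle conjugate to $\alpha \otimes \id_\ZZ$ if and only if $F(A)^\alpha$ has no characters.
\end{cor}
\begin{proof}
Necessity is clear. For sufficiency, choose as before a separable unital subalgebra $D \subset F(A)^\alpha$ without characters. Let $C \subset F(A)^\alpha$ be any separable subalgebra, and fix representing sequences for countable dense subsets of $C$ and $D$. Reindex the sequences for $D$ so that their $n$-th terms commute, up to $1/n$, with the $n$-th terms of the first $n$ sequences for $C$. The new indices can be chosen so that the countably many conditions expressing the $*$-algebraic relations, the norms, centrality and invariance still hold in the limit. This yields a unital $*$-homomorphism $D \ra F(A)^\alpha \cap C'$. By induction we obtain a sequence of unital $*$-homomorphisms $D \ra F(A)^\alpha$ with commuting ranges, hence a unital $*$-homomorphism $D^{\otimes \infty} \ra F(A)^\alpha$. Theorem \ref{thm-powers} completes the proof.
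\end{proof}

For reduced group $C^*$-algebras, Theorem \ref{thm-central} turns non-amenability of centralizers into $\ZZ$-stability.

\begin{cor}
\label{cor-groups}
Let $G$ be a countable group and $\Gamma$ a non-amenable group. If the centralizer of every finite subset of $G$ contains a copy of $\Gamma$, then $C^*_r(G)$ is $\ZZ$-stable.
\end{cor}
\begin{proof}
Enumerate $G$ and choose embeddings of $\Gamma$ into the centralizer of the first $n$ elements, for each $n$. They induce unital embeddings $C^*_r(\Gamma) \ra C^*_r(G)$, which together define a unital $*$-homomorphism $C^*_r(\Gamma) \ra F(C^*_r(G))$. Since $C^*_r(\Gamma)$ has no characters, neither has $F(C^*_r(G))$.
\end{proof}

\section{Final remarks}
For a separable unital $C^*$-algebra, Theorem \ref{thm-central} reduces $\ZZ$-stability to a single algebraic condition. It is enough to solve equation (\ref{eq-witness}) approximately by approximately central elements, with the number of terms and the norms bounded independently of the accuracy. No approximately central matrix algebras or order zero maps have to be exhibited, and no information on traces is needed. Thus, in Corollary \ref{cor-groups}, the group $\Gamma$ need not contain a free subgroup.

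The integer $N$ produced in Theorem \ref{thm-powers} depends on the algebra $D$, and we have made no attempt to keep it small. It would be interesting to know how fast the optimal $N$ can grow in terms of the weak divisibility numbers of \cite{robert-rordam}. Sharp bounds of this kind could help to decide which tensor products $\bigotimes_n D_n$ are $\ZZ$-stable when the uniformity assumed in Corollary \ref{cor-seq} fails.

\begin{thebibliography}{99}

\bibitem{ando-kirchberg} H. Ando and E. Kirchberg, \textit{Non-commutativity of the central sequence algebra for separable non-type I $C^*$-algebras}, J. Lond. Math. Soc. (2) 94 (2016), 280--294.

\bibitem{bassi} J. Bassi, \textit{On $C^*$-algebras associated to actions of discrete subgroups of $\mathrm{SL}(2,\rr)$ on the punctured plane}, arXiv preprint, 2018.

\bibitem{brown-ozawa} N. P. Brown and N. Ozawa, \textit{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

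\bibitem{dadarlat-toms} M. Dadarlat and A. S. Toms, \textit{$\ZZ$-stability and infinite tensor powers of $C^*$-algebras}, Adv. Math. 220 (2009), 341--366.

\bibitem{regular} S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and S. White, \textit{Regular simple nuclear $C^*$-algebras}, arXiv:2610.09390.

\bibitem{jiang-su} X. Jiang and H. Su, \textit{On a simple unital projectionless $C^*$-algebra}, Amer. J. Math. 121 (1999), 359--413.

\bibitem{jordan-wigner} P. Jordan and E. Wigner, \textit{\"Uber das Paulische \"Aquivalenzverbot}, Z. Phys. 47 (1928), 631--651.

\bibitem{kirchberg} E. Kirchberg, \textit{Central sequences in $C^*$-algebras and strongly purely infinite algebras}, in: Operator Algebras, The Abel Symposium 2004, Springer, 2006, 175--231.

\bibitem{kr-central} E. Kirchberg and M. R{\o}rdam, \textit{Central sequence $C^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014), 175--214.

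\bibitem{kr-char} E. Kirchberg and M. R{\o}rdam, \textit{When central sequence $C^*$-algebras have characters}, Internat. J. Math. 26 (2015), 1550049.

\bibitem{mcduff} D. McDuff, \textit{Central sequences and the hyperfinite factor}, Proc. London Math. Soc. (3) 21 (1970), 443--461.

\bibitem{openai} OpenAI, \textit{Cuntz comparison and Jiang--Su absorption}, preprint, 2026, github.com/openai/math.

\bibitem{ptv} F. Perera, H. Thiel and E. Vilalta, \textit{Centrally pure $C^*$-algebras}, preprint.

\bibitem{robert-rordam} L. Robert and M. R{\o}rdam, \textit{Divisibility properties for $C^*$-algebras}, Proc. Lond. Math. Soc. (3) 106 (2013), 1330--1370.

\bibitem{rordam} M. R{\o}rdam, \textit{The stable and the real rank of $\ZZ$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004), 1065--1084.

\bibitem{rordam-winter} M. R{\o}rdam and W. Winter, \textit{The Jiang--Su algebra revisited}, J. Reine Angew. Math. 642 (2010), 129--155.

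\bibitem{sierakowski} A. Sierakowski, \textit{Discrete crossed product $C^*$-algebras}, PhD thesis, University of Copenhagen, 2009.

\bibitem{szabo} G. Szab\'o, \textit{Strongly self-absorbing $C^*$-dynamical systems}, Trans. Amer. Math. Soc. 370 (2018), 99--130.

\bibitem{toms-winter} A. S. Toms and W. Winter, \textit{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. 359 (2007), 3999--4029.

\end{thebibliography}

\end{document}
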